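\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Optimal Exponents for Integral Kernels}

{\LARGE on Weakly Pseudoconvex Domains}

\bigskip
\textbf{ABSTRACT}
\end{center}

\textit{On every bounded pseudoconvex domain with $C^4$ boundary we construct a Cauchy-Fantappi\'e kernel whose $\db$-estimate holds with exponent $3/4$. Range's kernel gives the exponents below $2/3$. For $C^3$ boundaries we reach $2/3$ itself. In dimension at least three both values are optimal among reproducing operators of comparable size. Even for $C^\infty$ boundaries one cannot in general exceed $5/6$, and on a certain domain of finite type no holomorphic kernel of this size exists.}

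\section{Introduction}

The Cauchy kernel reproduces holomorphic functions, is holomorphic in the parameter, and misses uniform integrability only by a logarithm. The kernels of Henkin and Ramirez have these three properties on strictly pseudoconvex domains (see [Ra86]). They depend on holomorphic support functions, which a weakly pseudoconvex domain need not possess [KoNi73].

Range [Ra13] proposed to relax the second property. Let $D\subset\subset\C^n$ be pseudoconvex with $C^3$ boundary, let $d(z)=\operatorname{dist}(z,bD)$, and write $|f|_0$ for the supremum norm. By adding $K|\zeta-z|^3$ to the Levi polynomial, he obtained an operator $T$ which reproduces holomorphic functions and satisfies
\begin{equation}\label{range}
|Tf(z)|\le C|f|_0\,d(z)^{-\epsilon},\qquad |\db Tf(z)|\le C|f|_0\,d(z)^{\delta-1}
\end{equation}
for every $\epsilon>0$ and every $\delta<2/3$ (Proposition 11 and Theorem 9 of [Ra13]). The same range of $\delta$ appears in [Ra15], and we know of no later improvement for general domains. One would hope that all $\delta<1$ can be reached when $bD$ is smooth, or at least when it is of finite type. We prove the following.

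\medskip
a) \emph{For $C^k$ boundaries, $k=3,4$, an explicit kernel gives $\delta=1-1/k$, with a logarithm in place of $d^{-\epsilon}$.}

b) \emph{For $n\ge3$ and each $k\ge 2$ there is a convex $C^k$ domain on which no $\delta>1-1/k$ can be reached. Thus a) is optimal.}

c) \emph{For $n\ge13$ there is a pseudoconvex $C^\infty$ domain on which no $\delta>5/6$ can be reached.}

d) \emph{On a pseudoconvex domain of finite type in $\C^6$, the exponents near $1$ cannot be reached. Its Bergman space $A^p$ is not complemented in $L^p$ for large $p$.}
\medskip

Statements b), c) and d) concern all linear reproducing operators. The best exponent for $C^\infty$ boundaries in high dimension therefore lies between $3/4$ and $5/6$. We do not determine it.

Our kernel follows Range's design. The additional ingredient is that, by Glaeser's inequality [Gl63], the square root of the Levi form controls the relevant third order terms. The work closest to the negative results is that of Du [Du26], who used long discs in a singular curve to disprove sup-norm estimates for \emph{solutions} of $\db u=f$ on domains of finite type. We also use such discs, but reproducing operators require a different obstruction. Ours is a curved set of frequencies, as in the ball multiplier problem [Fe71] and its application to tube domains [BB95]. We average projections as in [Ru62], and we accumulate local models as in [Si80]. A harmonic function with multivalued conjugate enters as it does in the worm domains [DF77]. On those domains, which are of infinite type, $L^p$ irregularity of the Bergman projection is known [BS12].

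\section{Construction of the support function}

In sections 2 to 5, $k\in\{3,4\}$ and $D=\{r<0\}$ is bounded and pseudoconvex, with defining function $r\in C^k(\C^n)$. We take $\zeta\in bD$ and $z\in\overline D$, and put $h=z-\zeta$. Vectors used as subscripts denote derivatives of $r$ at $\zeta$:
\[
r_a=\sum_j\frac{\partial r}{\partial\zeta_j}a_j,\qquad r_{a\bar b}=\sum_{j,l}\frac{\partial^2r}{\partial\zeta_j\partial\bar\zeta_l}a_j\bar b_l,\qquad\text{and so on.}
\]
For a large constant $K$ define
\[
F(\zeta,z)=-r_h-\tfrac12r_{hh}-\tfrac16r_{hhh},\qquad \Phi(\zeta,z)=F(\zeta,z)+K|h|^k,
\]
where the cubic term of $F$ is omitted if $k=3$. For $k=3$ this is Range's support function.

Let $T_\zeta=\{a:r_a=0\}$, and let $N\perp T_\zeta$ satisfy $r_N=1$. Then $\pi a=a-r_aN$ is the orthogonal projection onto $T_\zeta$. The Hermitian form $\Lv_\zeta(a,b)=r_{\pi a\,\overline{\pi b}}$ on $\C^n$ is defined and of class $C^{k-2}$ for $\zeta$ near $bD$. On $bD$ one has $\Lv_\zeta(a):=\Lv_\zeta(a,a)\ge0$. For $\rho>0$ put
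\[
H_{\zeta,\rho}(a)=\Lv_\zeta(a)+\rho^{k-2}|a|^2,\qquad B(a,c,b)=r_{ac\bar b}-r_{ac}r_{N\bar b}.
\]

\begin{lemma}\label{levi}
i) If $\zeta,\zeta'\in bD$ and $|\zeta-\zeta'|\lesssim\rho$, then $H_{\zeta',\rho}\approx H_{\zeta,\rho}$.

ii) If $k=4$, $a,b,c\in T_\zeta$ and $|c|\lesssim\rho$, then
\[
|B(a,c,b)|\lesssim H_{\zeta,\rho}(a)^{1/2}H_{\zeta,\rho}(b)^{1/2},\qquad |B(c,c,c)|\lesssim|c|^2\Lv_\zeta(c)^{1/2}.
\]
\end{lemma}

\textit{Proof.} For $k=3$, i) holds because $\Lv_\zeta$ is Lipschitz in $\zeta$. Let $k=4$. For $|a|=1$ the function $\lambda(\zeta)=\Lv_\zeta(a)$ is nonnegative on the compact manifold $bD$ and has bounded $C^2$ norm. Taylor's formula, with a step proportional to $\lambda^{1/2}$, gives Glaeser's inequality $|\nabla_{bD}\lambda|\lesssim\lambda^{1/2}$. Hence $\lambda(\zeta')\le\lambda(\zeta)+C\rho\lambda(\zeta)^{1/2}+C\rho^2$, which proves i).

Both $c$ and $ic$ are tangent to $bD$. So the $(1,0)$ derivative in $\zeta$ in the direction $c$ satisfies
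\[
|\partial_c\Lv(a,a)|\lesssim|c||a|\Lv(a)^{1/2}\lesssim H(a).
\]
Polarization gives $|\partial_c\Lv(a,b)|\lesssim H(a)^{1/2}H(b)^{1/2}$. For $a,b\in T_\zeta$ one has $\partial_c(\pi a)=-r_{ac}N$ and $\partial_c\overline{\pi b}=-r_{c\bar b}\overline N$ at $\zeta$. Therefore
\[
\partial_c\Lv(a,b)=B(a,c,b)-\Lv(c,b)\,r_{a\bar N}.
\]
The last term is $O(|a||c|\Lv(b)^{1/2})$, and both estimates in ii) follow. $\blacksquare$

\section{Estimations for the support function}

\begin{proposition}\label{lower}
If $K$ is sufficiently large, then on $bD\times\overline D$
\[
|\Phi|\gtrsim|F|+d(z)+\Lv_\zeta(h)+|h|^k.
\]
\end{proposition}

\textit{Proof.} Let $k=4$. Taylor's formula reads
\[
r(z)=-2\re F+r_{h\bar h}+\re r_{hh\bar h}+O(|h|^4).
\]
Write $h=c+r_hN$ with $c=\pi h$. Then $|r_h|\lesssim|F|+|h|^2$, and more precisely $r_h=-\frac12r_{cc}+O(|F|+|h|^3)$. Modulo $O(|F||h|+|h|^4)$ we obtain
\[
r_{h\bar h}\equiv\Lv(c)+2\re(r_hr_{N\bar c})\equiv\Lv(c)-\re(r_{cc}r_{N\bar c}),\qquad r_{hh\bar h}\equiv r_{cc\bar c}.
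\]
Thus $r(z)\equiv-2\re F+\Lv(c)+\re B(c,c,c)$. By Lemma \ref{levi}, $|B(c,c,c)|\le\frac12\Lv(c)+C|h|^4$. It follows that
\begin{equation}\label{taylor}
|r(z)|+\tfrac12\Lv_\zeta(h)\le2\re F+C_0|h||F|+C_0|h|^k,
\end{equation}
with $C_0$ independent of $K$. For $k=3$ this follows directly from the second order expansion and $r_{h\bar h}=\Lv(c)+O(|h||r_h|)$.

Put $X=K|h|^k$, with $K\ge4C_0$. If $|h|\le1/(2C_0)$, then (\ref{taylor}) gives
\[
|\Phi|\ge\re F+X\ge\tfrac78X-\tfrac14|F|\ge\tfrac58X-\tfrac14|\Phi|,
\]
so $X\le2|\Phi|$. For the remaining $h$ the same bound holds once $K$ is so large that $|F|\le X/2$ there. Hence $|F|\le3|\Phi|$, and (\ref{taylor}) controls the other two terms. $\blacksquare$

\medskip
We fix such a $K$. Let $\lambda_1(\zeta),\dots,\lambda_{n-1}(\zeta)$ be the eigenvalues of $\Lv_\zeta$ on $T_\zeta$, and set
\[
M_t(\zeta)=\prod_{j=1}^{n-1}\bigl(\lambda_j(\zeta)+t^{1-2/k}\bigr),\qquad E_t(z)=\{\zeta\in bD:|\Phi(\zeta,z)|\le t\}.
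\]

\begin{proposition}\label{volume}
For $0<t\le\max|\Phi|$ and $z\in\overline D$, one has $\int_{E_t(z)}M_t\,dS\lesssim t^n$.
\end{proposition}

\textit{Proof.} We may assume that $t$ is small and that $E_t$ contains a point $\zeta^0$. Put $\rho=t^{1/k}$. For $\zeta\in E_t$, Proposition \ref{lower} gives $|h|\lesssim\rho$ and $H_{\zeta,\rho}(h)\lesssim t$. By Lemma \ref{levi}, $H_{\zeta,\rho}\approx H_{\zeta^0,\rho}$, and so $H_{\zeta^0,\rho}(\zeta-\zeta^0)\lesssim t$. Comparing determinants also gives $M_t(\zeta)\approx M_t(\zeta^0)$.

Choose unitary coordinates centered at $\zeta^0$ which diagonalize $\Lv_{\zeta^0}$, with $\partial r(\zeta^0)$ a positive multiple of $d\zeta_n$. On $E_t$ one has $|\zeta_j|^2\lesssim t/(\lambda_j(\zeta^0)+\rho^{k-2})$ for $j<n$. Near $\zeta^0$, the boundary is a graph over $(\zeta_1,\dots,\zeta_{n-1},\im\zeta_n)$. Since $d_\zeta F=\partial r+O(|h|)$, the derivative of $\im F$ in the last variable is bounded below. The condition $|\im F|\le t$ thus confines that variable to a set of length $O(t)$. So $E_t$ has measure $O(t^n/M_t(\zeta^0))$. $\blacksquare$

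\section{The generating form}

Define the $(1,0)$ form $s=\sum s_jd\zeta_j$ by its value on a vector $a$:
\[
s(a)=r_a+\tfrac12r_{ah}+\tfrac16r_{ahh}-K|h|^{k-2}\sum_j\bar h_ja_j.
\]
Again the term $r_{ahh}$ is omitted if $k=3$. Then $s(\zeta-z)=\Phi$. By Proposition \ref{lower}, $W=s/\Phi$ is a $C^1$ generating form on all of $bD\times D$, so no patching is needed. Put
\[
\Omega_0(W)=(2\pi i)^{-n}\frac{s\wedge(\db_\zeta s)^{n-1}}{\Phi^n},\qquad Tf(z)=\int_{bD}f\,\Omega_0(W).
\]
The Cauchy-Fantappi\'e formula [Ra86, Ch.~IV] states that $Tf=f$ for $f\in\mathcal O(D)\cap C(\overline D)$.

\begin{lemma}\label{kernel}
With $t=|\Phi(\zeta,z)|$, the pull-back of $\Omega_0(W)$ to $bD$ satisfies
\[
|\Omega_0(W)|\lesssim t^{-n}M_t(\zeta),\qquad|\db_z\Omega_0(W)|\lesssim t^{-n-1/k}M_t(\zeta).
\]
\end{lemma}

\textit{Proof.} Fix $(\zeta,z)$ and an orthonormal eigenbasis $e_1,\dots,e_{n-1}$ of $\Lv_\zeta$ on $T_\zeta$. Put $\rho=t^{1/k}\gtrsim|h|$, $\mu_0=\rho^{k-2}$ and $\mu_j=\lambda_j+\mu_0$.

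The pull-back of $\partial r\wedge\db r$ vanishes. Hence, up to a bounded factor independent of $z$, the density of $s\wedge(\db_\zeta s)^{n-1}$ is the determinant $\Delta$ of the forms $s,\partial_{\bar e_1}s,\dots,\partial_{\bar e_{n-1}}s$ evaluated on $N,e_1,\dots,e_{n-1}$. Replace $N$ by $e_0'=\mu_0N$ and $e_i$ by $e_i'=e_i-\frac12r_{e_ih}N$. We keep these vectors frozen when differentiating. The new matrix $(m_{ji})_{0\le i,j<n}$ has determinant $\mu_0\Delta$.

We claim that $|m_{ji}|\lesssim(\mu_i\mu_j)^{1/2}$. This is clear for $i=0$. Let $i,j\ge1$. If $k=3$, then $s(e_i')=O(|h|)$ and $(\partial_{\bar e_j}s)(e_i')=\lambda_i\delta_{ij}+O(|h|)$, which suffices. If $k=4$, then
\[
s(e_i')=O(|h|^2),\qquad(\partial_{\bar e_j}s)(e_i')=\lambda_i\delta_{ij}+\tfrac12B(e_i,h,e_j)+O(|h|^2).
\]
Since $|r_h|\lesssim|F|+|h|^2\lesssim\rho^2$, we may replace $h$ by $\pi h$ in $B$. Lemma \ref{levi} now proves the claim, and so $|\Delta|\lesssim\mu_1\cdots\mu_{n-1}=M_t$.

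Only the last term of $s$ fails to be holomorphic in $z$. Thus $|\db_zm_{ji}|\lesssim\rho^{k-3}\le\rho^{-1}(\mu_i\mu_j)^{1/2}$, and $|\db_z\Delta|\lesssim M_t/\rho$. Finally, $|\db_z\Phi|\lesssim|h|^{k-1}\lesssim t/\rho$. $\blacksquare$

\section{Regularity properties}

\begin{theorem}\label{main}
Let $D\subset\subset\C^n$ be pseudoconvex with $C^k$ boundary, $k\in\{3,4\}$. The operator $T:C(bD)\to C^\infty(D)$ reproduces $\mathcal O(D)\cap C(\overline D)$, and
\[
|Tf(z)|\le C|f|_0\bigl(1+|\log d(z)|\bigr),\qquad|\db Tf(z)|\le C|f|_0\,d(z)^{-1/k}.
\]
Moreover, $\int_{bD}|\zeta-z|^\alpha|\Omega_0(W)|\le C_\alpha$ for every $\alpha>0$.
\end{theorem}

\textit{Proof.} The kernel is smooth in $z\in D$, so we may differentiate under the integral. Split $bD$ into the sets $E_t\setminus E_{t/2}$, where $t=2^{-j}\max|\Phi|$. Only those with $t\gtrsim d(z)$ are nonempty. By Proposition \ref{volume} and Lemma \ref{kernel}, the integrals of $|\Omega_0|$, $|\db_z\Omega_0|$ and $|\zeta-z|^\alpha|\Omega_0|$ over such a set are $O(1)$, $O(t^{-1/k})$ and $O(t^{\alpha/k})$. Now sum over $j$. $\blacksquare$

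\section{Limits of regularity}

Say that $\delta$ is \emph{excluded} on $D$ if, for some $\epsilon>0$, no linear operator $T:C(\overline D)\to C^1(D)$ both reproduces holomorphic polynomials and satisfies (\ref{range}). Operators on $C(bD)$ are a special case. By uniform approximation, any such $T$ reproduces all entire functions. If $\delta$ is excluded, so is every larger exponent.

\begin{theorem}\label{sharp}
i) For $n\ge3$ and each integer $k\ge2$, there is a bounded convex domain in $\C^n$ with $C^k$ boundary on which every $\delta>1-1/k$ is excluded.

ii) For $n\ge13$, there is a bounded pseudoconvex domain in $\C^n$ with $C^\infty$ boundary on which every $\delta>5/6$ is excluded. For $n\ge5$ the same holds with $21/22$ in place of $5/6$.

iii) There is a bounded pseudoconvex domain in $\C^6$ with real analytic boundary on which some $\delta<1$ is excluded.
\end{theorem}

The domain in iii) is of finite type, since its boundary is compact and real analytic [DF78].

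\begin{corollary}
On the domain in iii), for all large $p$, there is no bounded projection of $L^p(D)$ onto $A^p(D)$. The Bergman and Szeg\H o projections are both unbounded on $L^p$ for large $p$.
\end{corollary}

\textit{Proof.} A holomorphic function is bounded at $z$ by $Cd(z)^{-2n/p}$ times its Bergman or Hardy $p$-norm. A bounded projection would therefore satisfy (\ref{range}) with $\epsilon=2n/p$ and every $\delta$. $\blacksquare$

\medskip
We derive Theorem \ref{sharp} from a statement about model domains. From here on the notation of sections 2 to 5 is no longer in force, and $\Lv u$ denotes the full Levi form of a function $u$.

Write $x=(w,z)\in\C\times\C^{n-1}$. Given smooth plurisubharmonic functions $p_R(z)\ge0$, depending on a large parameter $R$, put
\[
G_R=\{\re w+p_R\le0\},\qquad G_R'=\{\re w+p_R<-1,\ |x|<R^{20}\}.
\]
Call $(p_R)$ an \emph{obstruction} if, for all large $R$, there is no compact $X\subset G_R$ and linear $S:C(X)\to C^1(G_R')$ which reproduces entire functions and satisfies
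\begin{equation}\label{model}
|Sf|\le R^{1/4}|f|_0,\qquad|\db Sf|\le R^{-20}|f|_0.
\end{equation}
An obstruction remains one if we add variables on which $p_R$ does not depend, as one sees by restricting to a slice.

\begin{proposition}\label{models}
a) The function $p_R(t)=(1+|\re t|^2)^{1/2}$ on $\C^2$, which does not depend on $R$, is an obstruction.

b) For $(N,k)=(10,6)$ and $(N,k)=(2,22)$, there is an obstruction on $\C^{2+N}$ consisting of real polynomials of degree at most $k$. Their coefficients are Laurent polynomials in $R$. One has $p_R\ge0$ for all $R>0$, and $\Lv p_R(V)\ge R^{-C}|V|^2$ for large $R$.
\end{proposition}

The proof is given in section 7.

\medskip
\textit{Proof of Theorem \ref{sharp}, i) and ii).} Use family a) for i) and family b) for ii). For a suitable $C_1\ge0$, the functions
\[
\phi_{R,m}(z)=R^{-C_1-km}p_R(R^mz),\qquad R\ge R_0,\quad m\ge21,
\]
form a bounded set in $C^k_{loc}$ in case i), and in $C^\infty_{loc}$ in case ii).

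Choose smooth, convex, nondecreasing functions $\Theta_1,\Theta_2$ on $\R$ as follows. The first vanishes on $(-\infty,1]$ and has positive derivative beyond. The second vanishes on $(-\infty,-1]$ and is the identity on $[1,\infty)$. Fix $a\in\C^{n-1}$ with $|a|=4$. Take a complex affine function $\Lambda$ with $\re\Lambda\ge1$ on the ball $B(a,3)$ and $\re\Lambda(0)<-1-\Theta_1(16)$. Then
\[
\Psi_0(z)=\Theta_2\bigl(\re\Lambda(z)+\Theta_1(|z-a|^2)\bigr)
\]
is convex and nonnegative, and it vanishes near $0$. It is at least $\re\Lambda+\Theta_1(|z-a|^2)$, with equality on $B(a,3)$. Let $0\le\chi\le1$ be a cutoff supported in $B(a,3)$ and equal to $1$ on $B(a,2)$.

The function $r_0=\re w+\Theta_1(|x|^2)$ defines a smooth bounded convex domain. Let $\mathbb B$ be an open ball containing its closure and the unit ball. Let $(m_j)$ take each integer value $m\ge21$ infinitely often. On $\mathbb B$ we define
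\[
r=r_0+\sum_{j\ge1}c_j\Psi_j(z/\rho_j),\qquad\Psi_j=\Psi_0+b_j\,\chi\,\phi_{R_j,m_j}(\cdot-a).
\]
The positive constants are chosen inductively, in the following order. The first three choices are uniform in $R_j$.

\begin{enumerate}
\item Take $\rho_j<1/10$ so small that $\Psi_0(z/\rho_i)=0$ for $|z|\le5\rho_j$ and $i<j$. Then $\Psi_i(z/\rho_i)=0$ there as well.
\item Take $b_j<1$ so small that $\Psi_j$ is plurisubharmonic (convex in case i)), and that $\Psi_j\ge\re\Lambda+b_j\phi_{R_j,m_j}(\cdot-a)$ at $z/\rho_j$ whenever $x\in\mathbb B$. This is possible because $\Psi_0$ is strictly convex on the support of $d\chi$, and $\Psi_0\ge\re\Lambda+\Theta_1(4)$ where $\chi\ne1$.
\item Take $c_j<1$ so small that the $j$-th summand has norm at most $c2^{-j}$ in $C^k(\mathbb B)$ in case i), and in $C^{j+1}(\mathbb B)$ in case ii). Here $c$ is a small fixed constant. Require also that this summand be at most $2^{-j}/\tau_i$ for all $i<j$, and that $c_j|\Lambda|\le1/4$ on $B(a,1)$.
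\item Take $R_j\ge\max(R_0+j,\,1/(b_jc_j))$, and put $\tau_j=R_j^{C_1+km_j}/(b_jc_j)$.
\end{enumerate}

Then $r$ is a small nonnegative perturbation of $r_0$, and $D=\{x\in\mathbb B:r<0\}$ is a domain of the required kind.

Fix $j$, drop the index from $R_j,m_j,\tau_j$, and use the affine coordinates
\[
w^*=\tau\bigl(w+c_j\Lambda(z/\rho_j)\bigr),\qquad z^*=R^m(z/\rho_j-a).
\]
By 2, $\tau r\ge\re w^*+p_R(z^*)$ on $\mathbb B$, so $\overline D$ is mapped into $G_R$. If $x^*\in G_R'$, then $|z/\rho_j-a|<1$ and $|x|<1$. The earlier summands vanish at such a point, and the later ones total at most $1/(2\tau)$. Hence $\tau r\le-1/2$ and $d(x)\gtrsim1/\tau$. The differential of $x^*\mapsto x$ is $O(R^{-m})$.

An operator satisfying (\ref{range}) with $\delta\le1$ thus induces an operator $S$ on the model, with
\begin{equation}\label{transfer}
|Sf|\lesssim\tau^\epsilon|f|_0,\qquad|\db Sf|\lesssim R^{-m}\tau^{1-\delta}|f|_0,
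\end{equation}
uniformly in $j$. Here $\tau\le R^{km+C_1+1}$. Given $\delta>1-1/k$, choose $m$ with $(km+C_1+1)(1-\delta)-m<-20$. Then choose $\epsilon>0$ with $(km+C_1+1)\epsilon<1/4$. For large $j$ with $m_j=m$ we obtain (\ref{model}), a contradiction.

\medskip
\textit{Proof of iii).} Take family b) with $N=2$, and use coordinates $(w,z_0,z)\in\C\times\C\times\C^4$. For a large integer $A$ put
\[
V(z_0,z)=R^{-A}p_R(R^{21}z),\qquad\text{where }R=|z_0|^{-2}.
\]
This is a nonnegative polynomial. For $|z|\le2$ and small $z_0$, its derivatives of order at most two are $O(|z_0|^{2A-C_2})$, and its Levi form in $z$ is at least $|z_0|^{2A+C_2}$. Here $C_2$ does not depend on $A$. Fix $A>2C_2+21$. For small $c>0$ the polynomial
\[
r=\re w+|z_0|^2+|w|^{2A}+|z|^{2A}+V(cz_0,z)
\]
is plurisubharmonic for $|z_0|,|z|<2$, because $2(2A-C_2)>2A+C_2$ controls the mixed terms. There it is a small nonnegative perturbation of a convex defining function. So $D=\{r<0\}$ is a bounded pseudoconvex domain with real analytic boundary, contained in $\{|w|,|z_0|,|z|<1\}$.

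For large $R$ put $s=1/(c\sqrt R)$, $\tau=R^A$, $w^*=\tau(w+2sz_0-s^2)-\frac14$ and $z^*=R^{21}z$. Then
\begin{align*}
\tau r={}&\re w^*+p_R(z^*)+\tfrac14+\tau\bigl(|w|^{2A}+|z|^{2A}\bigr)\\
&+\tau\bigl[\,|z_0-s|^2+V(cz_0,z)-V(cs,z)\bigr].
\end{align*}
On $\overline D$, for small $c$,
\[
|V(cz_0,z)-V(cs,z)|\le\tfrac12|z_0-s|^2+Cs^{2A-C_2}|z_0-s|.
\]
The bracket is therefore at least $-Cs^{4A-2C_2}=-o(1/\tau)$, and $(w^*,z^*)$ maps $\overline D$ into $G_R$. On the slice $z_0=s$, the points with $x^*\in G_R'$ have $|w|+|z|\lesssim1/R$, and hence $\tau r\le-1/2$. Apply $T$ to functions of $x^*$ and restrict to this slice. This gives (\ref{transfer}) with $m=21$, which is impossible if $\delta>1-1/A$ and $\epsilon<1/(4A)$. $\blacksquare$

\section{The model domains}

We prove Proposition \ref{models}. Write $z=(t,U)$ with $t\in\C^2$; in case a) there is no $U$. In both cases $p_R$ depends on $t$ only through $y=\re t$. Suppose that $S$ satisfies (\ref{model}) for some large $R$. Constants will be independent of $R$.

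For $s\in\R^3$, let $x+is$ denote translation in the variables $(w,t)$. Choose a smooth probability density $\chi$, supported in $|s|<R^{20}/2$, with $\int|\nabla\chi|\lesssim R^{-20}$. For $f$ continuous on $G_R$, with finite supremum $\|f\|$, define
\[
\widetilde Sf(x)=\int\chi(s)\,S[f(\cdot-is)](x+is)\,ds,\qquad x\in G_R',\quad|x|<R^{20}/2.
\]
Then $\widetilde S$ reproduces entire functions, and $|\widetilde Sf|\le R^{1/4}\|f\|$.

Say that $f$ has \emph{frequency} $\Xi\in\R^3$ if $f(x+is)=e^{i\Xi\cdot s}f(x)$. In that case $g=\widetilde Sf$ equals $\int\chi(s)e^{-i\Xi\cdot s}Sf(x+is)\,ds$. Derivatives in the translation directions may be put on $\chi$, so
\begin{equation}\label{approx}
|\db g|+\bigl|\nabla_sg(x+is)|_{s=0}-i\Xi g\bigr|\lesssim R^{-19}\|f\|.
\end{equation}

Let $I=[1/4,1/2]$ and $\eta=R^{-2/3}$. Let $\xi=\xi(\sigma)=(\sigma,\mu(\sigma))$ be a fixed smooth curve with $\mu''\ne0$ on $I$.

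\begin{lemma}\label{vdc}
Let $\vartheta=\im t+\omega(U)$, with $\omega$ smooth and $\R^2$-valued. Let $f_\sigma=e^{i\im w+i\xi(\sigma)\cdot\vartheta}a_\sigma$, where $a_\sigma$ is smooth and independent of $\im w$ and $\im t$. Assume that $\sup_\sigma|a_\sigma|+\int_I|\partial_\sigma a_\sigma|\,d\sigma\lesssim1$ on $G_R$. Then $f_\sigma^\eta=e^{i\eta\vartheta_2}f_\sigma$ has frequency $(1,\sigma,\mu+\eta)$, and
\[
\Bigl|\int_I(\widetilde Sf_\sigma-\widetilde Sf_\sigma^\eta)\,d\sigma\Bigr|\lesssim R^{-1/12}.
\]
\end{lemma}

\textit{Proof.} Van der Corput's lemma [St93, Ch.~VIII, \S1.2] bounds $|\int_Ie^{i\varphi}a|$ by $C(\min|\varphi''|)^{-1/2}(\sup|a|+\int|a'|)$. So $|\int_If_\sigma\,d\sigma|\lesssim|\vartheta_2|^{-1/2}$ on $G_R$. Since $|1-e^{i\eta\vartheta_2}|\le2|\eta\vartheta_2|^{1/2}$, we get $\|\int_I(f_\sigma-f^\eta_\sigma)\,d\sigma\|\lesssim\eta^{1/2}$. Now apply $\widetilde S$. $\blacksquare$

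\medskip
In each case we shall see that $\widetilde S$ essentially preserves $f_\sigma$, while a suitable value or coefficient of $\widetilde Sf_\sigma^\eta$ is small.

\medskip
\textit{Proof of Proposition \ref{models} a).} Take $\mu=\sqrt{1-\sigma^2}$, $\omega=0$ and $f_\sigma=e^{w+\xi\cdot t}$. On $G_R$ the amplitude $a_\sigma=e^{\re w+\xi\cdot y}$ is at most $1$, and it is monotone in $\sigma$ on each of at most two intervals. So Lemma \ref{vdc} applies.

Consider the complex line $x(\zeta)=(-3-\zeta,\zeta\xi)$ near the real segment $0\le\zeta\le R$. It lies in the domain of $\widetilde Sf$ there. By (\ref{approx}), the function $\gamma(\zeta)=\widetilde Sf^\eta_\sigma(x(\zeta))$ satisfies $\gamma'=\eta\mu\gamma+O(R^{-19})$ along this segment. Since $|\gamma(R)|\le R^{1/4}$, integrating back to $0$ gives $\gamma(0)=O(R^{-18})$. On the other hand, $\widetilde Sf_\sigma(x(0))=e^{-3}$. This contradicts Lemma \ref{vdc}. $\blacksquare$

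\medskip
\textit{Proof of Proposition \ref{models} b).} There are four steps.

\smallskip
\emph{Step 1: six lines.} For $u\in\C^2$ put
\[
q=(u_1^2-1)(u_2^4-5u_2^2+4),\qquad Q=\tfrac12(3u_1-u_1^3).
\]
The zero set of $q$ consists of the vertical lines $u_1=\pm1$ and the horizontal lines $u_2=l$, where $l\in\{\pm1,\pm2\}$. Let $P^{\pm1}=(\pm1,0)$ and $P^{\pm2}=(0,\pm1)$. Let $P=(P_1,P_2)$ be the polynomial in $u_2$ of degree at most $7$ with $P(l)=P^l$ and $P'(l)=0$ for all four $l$. Then $Q(\pm1)=\pm1$, and $q$ divides $Q'P_j'$.

If $N=2$, let $U=u$; the map $v$ below is then absent. If $N=10$, let $U=(a_1,a_2,a_3,b_1,\dots,b_7)$ and $u=(a_1,b_1)$. Let $v\in\C^8$ have the components $a_j-a_1a_{j-1}$ and $b_j-b_1b_{j-1}$, $j\ge2$. Then $U\mapsto(u,v)$ is a polynomial automorphism. Extend $q,Q,P$ to $\C^{10}$ by replacing $u_1^j$ by $a_j$ and $u_2^j$ by $b_j$. This changes them by elements of the ideal $(v)$, and makes $Q,P$ linear and $q$ quadratic.

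In both cases set
\[
\Gamma=(q,v),\qquad Y=\{\Gamma=0\},\qquad\beta=\im Q\,\re P\in\R^2.
\]
Both $\Gamma$ and $\beta$ have degree at most $k/2-1$. On the vertical lines of $Y$ one has $\beta=0$. On the horizontal line $u_2=l$ one has $\beta=P^l\im Q$.

Put $\langle U\rangle^2=1+|U|^2$, and write $A\preceq B$ for $A\le C\langle U\rangle^CB$. The Levi form of $|\Gamma|^2\langle U\rangle^2$ is
\[
\ell(V)=|d\Gamma(V)|^2+|d\Gamma(V)\otimes U+\Gamma\otimes V|^2.
\]
Also $\Lv\beta_j(V)=\frac12\im\bigl(dQ(V)\overline{dP_j(V)}\bigr)$. Since $q$ divides $Q'P_j'$ on $\{v=0\}$,
\begin{equation}\label{beta}
|\Lv\beta(V)|\preceq\bigl(|\Gamma||V|+|d\Gamma(V)|\bigr)|V|\preceq\ell(V)^{1/2}|V|.
\end{equation}

\smallskip
\emph{Step 2: the defining function.} Let $\kappa=R^{-8k}$ and $M=R^{m_0}$, where $m_0$ is a large fixed integer. No exponent $C$ below depends on $m_0$. With $Z^2=1+|y|^2+|U|^2$, define
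\begin{gather*}
\psi(y,U)=R^{-4}|u_1|^2+R^{-2}|u_2|^2+\kappa Z^k+M|\Gamma|^2\langle U\rangle^2,\\
p_R=\tfrac12|y-\beta|^2+\psi,\qquad\psi_0(U)=\psi(0,U)\le\psi.
\end{gather*}
Then $\Lv\psi(V)\gtrsim\kappa Z^{k-2}|V|^2+M\ell(V)$, where $\ell$ acts on the $U$-component of $V$. We claim that
\begin{equation}\label{absorb}
|b\cdot\Lv\beta|\le\tfrac14\Lv\psi\qquad\text{for }b\in\R^2\text{ with }|b|\lesssim Z^{k/2-1}.
\end{equation}
If $Z\ge1/\kappa$, the left side is $O(Z^{k-4}|V|^2)$, which is small enough. If $Z\le1/\kappa$, it is at most $\kappa^{-C}\ell^{1/2}|V|$ by (\ref{beta}), which suffices when $m_0$ is large.

The Levi form of $\frac12|y-\beta|^2$ is at least $-(y-\beta)\cdot\Lv\beta$. So (\ref{absorb}) gives $\Lv p_R(V)\gtrsim\kappa|V|^2$. It remains to prove that $(p_R)$ is an obstruction.

Consider the following analytic discs in $\{w=-4,\ v=0\}$:
\begin{align*}
D_\pm(\zeta)&:\quad t=0,\quad u=(\pm1,\zeta),&&|\zeta|\le R,\\
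D_l(\zeta)&:\quad t=-iQ(\zeta)P^l,\quad u=(\zeta,l),&&|\zeta|\le R^2.
\end{align*}
On them $y=\beta$, $\Gamma=0$ and $|x|\lesssim R^7$. Hence $p_R\le2$ there, and the discs lie in the domain of $\widetilde Sf$. They meet up to imaginary translations:
\begin{equation}\label{meet}
D_l(\pm1)=D_\pm(l)+i(0,\mp P^l).
\end{equation}

\smallskip
\emph{Step 3: test functions.} Take $\mu=\arctan(2\tan\sigma)$. Then $\mu'=2/(1+3\sin^2\sigma)$, so $\mu''\ne0$ on $I$. The angles $\theta_l=\xi\cdot P^l$ satisfy $\tan\theta_l=l\tan\sigma$. Put
\begin{gather*}
\gamma_\pm=1\pm iu_2\tan\sigma,\qquad\beta_l=\beta-P^l\im Q,\\
c_l=\frac{1+u_1}2e^{-i\theta_l}\gamma_++\frac{1-u_1}2e^{i\theta_l}\gamma_-.
\end{gather*}
Note that $c_l=1/\cos\theta_l$ on $u_2=l$.

Let $\nu=2N+2$. Choose polynomials $\rho_l(u_2)$ with $\sum\rho_l=1$, such that $(u_2-l')^\nu$ divides $\rho_l$ for $l'\ne l$. Let $\chi_0$ be a smooth compactly supported function on $\R^2=\C$, equal to $1$ on the disc of radius $2$. Define
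\[
g_\sigma(U)=\sum_l\rho_l\,\chi_0(\beta_l)\,c_l\,e^{i\theta_lQ},\qquad f_\sigma=R^{-1}e^{w+\xi\cdot t}g_\sigma.
\]
On the vertical lines $g_\sigma=\gamma_\pm$. On the horizontal lines $g_\sigma=e^{i\theta_lQ}/\cos\theta_l$.

We first check the hypothesis of Lemma \ref{vdc}, with $\omega=(1-\chi_0(u_1))\re Q\,\re P$. The amplitude is $a_\sigma=R^{-1}e^{\re w+\xi\cdot(y-\beta)}B_\sigma$, where
\[
B_\sigma=g_\sigma e^{\xi\cdot\beta-i\xi\cdot\omega}=\sum_l\rho_l\,\chi_0(\beta_l)e^{\xi\cdot\beta_l}\,c_l\,e^{i\xi\cdot(P^l\re Q-\omega)}.
\]
The $U$-gradients of $B_\sigma$ and $\partial_\sigma B_\sigma$ are $\preceq1$. On the vertical lines $B_\sigma=\gamma_\pm$. On the horizontal lines $B_\sigma=e^{i\theta_l\chi_0(u_1)\re Q}/\cos\theta_l$. In the coordinates $(u,v)$, one reaches $Y$ by setting $v=0$ and moving one $u_j$ to the nearest root, over a distance $\preceq|\Gamma|^{1/6}$. Hence
\[
|B_\sigma|+|\partial_\sigma B_\sigma|\lesssim1+|u_2|+\langle U\rangle^C|\Gamma|^{1/6}.
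\]
After multiplication by $e^{-\psi_0}$, the right side is $O(R+\kappa^{-C}M^{-1/12})$. This is $O(R)$ if $m_0$ is large. On $G_R$ one has $e^{\re w}\le e^{-|y-\beta|^2/2-\psi_0}$, and therefore $|a_\sigma|+|\partial_\sigma a_\sigma|\lesssim1$.

Next we show that $f_\sigma$ is close to an entire function. One has $|\beta_l|\preceq|u_1^2-1||u_2-l|+|v|$, so $|\rho_l||\beta_l|^\nu\preceq|\Gamma|^\nu$. Since $|\beta_l|\ge1$ wherever $\chi_0(\beta_l)$ is not locally constant,
\[
|\db g_\sigma|\,e^{\xi\cdot\beta}\preceq|\Gamma|^\nu.
\]
By (\ref{absorb}), the weight $\varphi=\frac12\psi_0-\xi\cdot\beta$ satisfies $\Lv\varphi(V)\gtrsim\kappa|V|^2$. Moreover,
\[
|\db g_\sigma|\,e^{-\varphi}\le\kappa^{-C}M^{-\nu/2}\langle U\rangle^{-N-1}.
\]
H\"ormander's theorem [Ho65] gives a function $E$ on $\C^N$ with
\[
\db E=\db g_\sigma,\qquad\int|E|^2e^{-2\varphi}\lesssim\kappa^{-1}\int|\db g_\sigma|^2e^{-2\varphi}.
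\]
The weight has bounded oscillation on the ball $B$ with center $U$ and radius $\rho=M^{-1}\langle U\rangle^{-k}$. We use the standard interior estimate
\[
|E(U)|\lesssim\rho^{-N}\|E\|_{L^2(B)}+\rho\sup_B|\db E|.
\]
It yields $|E|e^{-\varphi}\le\kappa^{-C}M^{-1}\langle U\rangle^{kN}$. Thus $|E|e^{\xi\cdot\beta-\psi_0}\le1$ when $m_0$ is large. The entire function $R^{-1}e^{w+\xi\cdot t}(g_\sigma-E)$ therefore differs from $f_\sigma$ by $O(R^{-1})$ on $G_R$. Consequently
\begin{equation}\label{repro}
|\widetilde Sf_\sigma-f_\sigma|\lesssim R^{-3/4}.
\end{equation}

\smallskip
\emph{Step 4: the contradiction.} Define
\[
Jg=\frac1{2\pi}\int_0^{2\pi}(g\circ D_+-g\circ D_-)(Re^{i\phi})\,e^{-i\phi}\,d\phi.
\]
Then $Jf_\sigma=2ie^{-4}\tan\sigma$. By (\ref{repro}), $|\int_IJ\widetilde Sf_\sigma\,d\sigma|\gtrsim1$.

Now let $g=\widetilde Sf^\eta_\sigma$, so that $|g|\lesssim R^{1/4}$. For each of the six discs, the radius times the derivative of the parametrization is $O(R^7)$. By (\ref{approx}) and the Cauchy-Pompeiu formula, $g$ differs on each disc by $O(R^{-12})$ from the Cauchy integral of its boundary values. Expand these integrals in power series. For $|\zeta|\le2$, with errors $O(R^{-7/4})$, we find that $g\circ D_l$ is constant and that
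\[
g\circ D_\pm(\zeta)=A_\pm+A'_\pm\zeta.
\]
Here $Jg=R(A'_+-A'_-)$.

Put $\theta'_l=(\sigma,\mu+\eta)\cdot P^l$. From (\ref{approx}) and (\ref{meet}),
\[
e^{-i\theta'_l}(A_++lA'_+)=e^{i\theta'_l}(A_-+lA'_-)+O(R^{-7/4}),\qquad l=\pm1,\pm2.
\]
Subtracting the equation for $-l$ from that for $l$ gives
\[
l\cot\theta'_l\,(A'_+-A'_-)=i(A_++A_-)+O(R^{-7/4}),\qquad l=1,2.
\]
Since $\cot\sigma=2\cot\mu$, one has $|\cot\theta_1'-2\cot\theta_2'|\gtrsim\eta$. Subtracting once more, we obtain
\[
|Jg|\lesssim R\cdot R^{-7/4}/\eta=R^{-1/12}.
\]
Together with Lemma \ref{vdc} this gives $1\lesssim R^{-1/12}$, which is false for large $R$. $\blacksquare$

\section{Concluding remarks}

For $n\ge3$, Theorems \ref{main} and \ref{sharp} identify the best exponent in (\ref{range}) as $2/3$ for $C^3$ boundaries and $3/4$ for $C^4$ boundaries. They also show that neither smoothness nor finite type guarantees exponents close to $1$.

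For $C^\infty$ boundaries and $n\ge13$, the interval $3/4<\delta\le5/6$ remains open. The bound $5/6$ comes from the degree of $p_R$. By the proof in section 6, an obstruction as in Proposition \ref{models} b), but of degree four, would make $3/4$ optimal for smooth domains as well. We do not know whether one exists. Our examples say nothing about $n=2$, or about $C^\infty$ boundaries in dimensions three and four.

\section*{References}

BB95\qquad B\'ekoll\'e, D., and Bonami, A.: Estimates for the Bergman and Szeg\H o projections in two symmetric domains of $\C^n$. \textit{Colloq. Math.} \textbf{68} (1995), 81--100.

BS12\qquad Barrett, D., and \c Sahuto\u glu, S.: Irregularity of the Bergman projection on worm domains in $\C^n$. \textit{Michigan Math. J.} \textbf{61} (2012), 187--198.

DF77\qquad Diederich, K., and Fornaess, J. E.: Pseudoconvex domains: an example with nontrivial Nebenh\"ulle. \textit{Math. Ann.} \textbf{225} (1977), 275--292.

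DF78\qquad Diederich, K., and Fornaess, J. E.: Pseudoconvex domains with real-analytic boundary. \textit{Ann. Math.} \textbf{107} (1978), 371--384.

Du26\qquad Du, Y.-H.: Failure of bounded $\db$-solvability on pseudoconvex domains of finite type. \textit{arXiv:2611.03127} (2026).

Fe71\qquad Fefferman, C.: The multiplier problem for the ball. \textit{Ann. Math.} \textbf{94} (1971), 330--336.

Gl63\qquad Glaeser, G.: Racine carr\'ee d'une fonction diff\'erentiable. \textit{Ann. Inst. Fourier} \textbf{13} (1963), 203--210.

Ho65\qquad H\"ormander, L.: $L^2$ estimates and existence theorems for the $\db$ operator. \textit{Acta Math.} \textbf{113} (1965), 89--152.

KoNi73\qquad Kohn, J. J., and Nirenberg, L.: A pseudoconvex domain not admitting a holomorphic support function. \textit{Math. Ann.} \textbf{201} (1973), 265--268.

Ra86\qquad Range, R. M.: \textit{Holomorphic Functions and Integral Representations in Several Complex Variables.} Springer, New York, 1986.

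Ra13\qquad Range, R. M.: An integral kernel for weakly pseudoconvex domains. \textit{Math. Ann.} \textbf{356} (2013); \textit{arXiv:1202.0251}, whose numbering we use.

Ra15\qquad Range, R. M.: A pointwise a-priori estimate for the $\db$-Neumann problem on weakly pseudoconvex domains. \textit{Pacific J. Math.} \textbf{275} (2015), 409--432.

Ru62\qquad Rudin, W.: Projections on invariant subspaces. \textit{Proc. Amer. Math. Soc.} \textbf{13} (1962), 429--432.

Si80\qquad Sibony, N.: Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee. \textit{Invent. Math.} \textbf{62} (1980), 235--242.

St93\qquad Stein, E. M.: \textit{Harmonic Analysis.} Princeton Univ. Press, 1993.

\end{document}
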